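\documentclass[article,a4paper,oneside,11pt]{memoir}
\counterwithout{section}{chapter}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[british]{babel}

\newcommand{\F}{\mathbb F}
\newcommand{\poly}{\mathrm{poly}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\title{Perfect packings of dense graphs\\ at almost polynomial order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be a graph on $k$ vertices. By a theorem of Wilson, $K_n$ decomposes
into copies of $H$ as soon as two divisibility conditions hold and
$n\geq n_0(H)$. We show that $n_0(H)\leq\exp((\log k)^{1+o(1)})$ for every
dense graph $H$, and hence for almost all graphs. The exponent $1$ cannot be
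lowered. For arbitrary graphs we show that
$n_0(H)\leq\exp((\log k)^{2+o(1)})$.

The proof turns the decomposition problem into a tiling problem for matrices of
bounded rank, and solves it with the Frankl--Wilson construction.
\end{abstract}

\section{Introduction}

An \emph{$H$-decomposition} of a graph $G$, also called a \emph{perfect packing}
of $H$ into $G$, is a partition of the edges of $G$ into copies of $H$. Write
$\gcd(H)$ for the greatest common divisor of the degrees of $H$. An
$H$-decomposition of $K_n$ can exist only if $e(H)$ divides $\binom n2$ and
$\gcd(H)$ divides $n-1$. We call such $n$ \emph{admissible}. Wilson proved that
all large admissible $n$ do allow a decomposition, first for complete graphs
$H$~\cite{wilson1} and then for all graphs~\cite{wilson2}. Let $n_0(H)$ be the
least integer $n_0\geq v(H)$ such that $K_n$ has an $H$-decomposition for every
admissible $n\geq n_0$.

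How large is $n_0(H)$? Ferber, Lee and Mousset~\cite{flm} describe this question
as out of reach, and turn to approximate packings of spanning graphs of bounded
degree from separable families. Kim, K\"uhn, Osthus and Tyomkyn~\cite{kkot}
removed the separability condition. In both papers the degrees are fixed while
$n$ grows. Wilson's theorem itself has been reproved and extended to hypergraphs
by Keevash~\cite{keevash1} and by Glock, K\"uhn, Lo and Osthus~\cite{gklo}.
Keevash's short proof~\cite{keevash2} gives the explicit bound
$n_0(K_k)\leq\exp(O(k^7\log k))$.

These proofs place most of the copies at random, and there is a heuristic reason
why this needs exponentially many vertices. A dense graph on $k$ vertices has
about $n^k$ possible positions, and each of its $\Omega(k^2)$ edges has a
constant chance of being occupied already. Our main result shows that the true
threshold is far smaller. Put
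\[ \eta=\eta(k)=\frac{\log\log\log k}{\sqrt{\log\log k}}, \]
and note that $\eta\to0$ as $k\to\infty$.

\begin{theorem}\label{thm:dense}
There is a constant $C$ such that the following holds for all large $k$. If $H$
has $k$ vertices and at least $k^2/\log\log k$ edges, then
\[ n_0(H)\leq\exp\big((\log k)^{1+C\eta}\big). \]
\end{theorem}

Almost all graphs satisfy the hypothesis. Since a copy of $H$ needs $k$
vertices, the exponent $1$ is best possible. Sparse graphs turn out to be
harder, and for them we lose one factor of $\log k$.

\begin{theorem}\label{thm:all}
There is a constant $C$ such that the following holds for all large $k$. If $H$
has $k$ vertices and at least one edge, then
\[ n_0(H)\leq\exp\big((\log k)^{2+C\eta}\big). \]
\end{theorem}

We do not obtain a polynomial bound, and we do not know whether one holds for
all graphs. We also do not know whether the exponent $2$ in
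Theorem~\ref{thm:all} can be reduced.

The proof begins with a colouring of a complete multipartite graph in which
every matrix of bounded rank selects a union of edge-disjoint cliques. It then
suffices to tile the set of colours by the values that such matrices take on the
edges of $H$. The natural way to do this is in rounds, with each round covering
a constant fraction of what is left and using a new coordinate. About $\log k$
rounds are needed. The main saving comes from letting all the rounds share only
$(\log k)^{o(1)}$ coordinates, some in characteristic $2$ and some in
characteristic $3$.

Several ingredients have earlier sources. Wilson~\cite{wilson3} used linear
algebra to separate overlapping blocks in a blow-up, and
Lemma~\ref{lem:rank} is a low-rank relative of his construction. Its symmetric
polynomials are familiar from Blom's key distribution scheme~\cite{blom}.
Gruslys, Leader and Tan~\cite{glt} filled the holes of a tiling by using new
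coordinates. The matrices in Lemma~\ref{lem:fw} are of the kind introduced by
Frankl and Wilson~\cite{fw}, in the form given by Barrington, Beigel and
Rudich~\cite{bbr}; see also Alon~\cite{alon}. For sparse graphs we use the set
systems of Nisan and Wigderson~\cite{nw}, in the weak form of Raz, Reingold and
Vadhan~\cite{rrv}. The use of an algebraic template that can be modified locally
is due to Keevash~\cite{keevash1}.

\subsection*{Notation}

We identify a graph with the indicator function of its edge set, so graphs can
be added and subtracted. An integer weighting of pairs is
\emph{$H$-decomposable} if it is a sum of copies of $H$. We write $K_q[s]$ for
the complete $q$-partite graph with parts of size $s$. A subgraph of a
multipartite graph is \emph{transversal} if its vertices lie in distinct parts.
Logarithms are natural, and all implied constants are absolute.

\section{Preliminaries}

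We use Linnik's theorem~\cite{linnik}, by which the least prime congruent to $1$
modulo $M\geq2$ is at most $M^{O(1)}$. We also use the following form of the
existence theorem for orthogonal Latin squares.

\begin{theorem}[Chowla, Erd\H{o}s and Straus~\cite{ces}]\label{thm:ces}
There is an integer $C_0\geq2$ such that $K_q[t]$ is $K_q$-decomposable whenever
$q\geq2$ and $t\geq q^{C_0}$.
\end{theorem}

Let $\pi_1,\dotsc,\pi_N$ be independent uniformly random bijections between
pairs of finite sets. An \emph{atomic event} is a conjunction of conditions of
the form $\pi_i(x)=y$. Two atomic events are \emph{adjacent} if they contain
conditions $\pi_i(x)=y$ and $\pi_i(x')=y'$ with $x=x'$ or $y=y'$. The next lemma
is the lopsided local lemma in this setting; see Lu and Sz\'ekely~\cite{ls} and
Harris and Srinivasan~\cite{hs}.

\begin{lemma}\label{lem:lll}
Let $\mathcal B$ be a family of atomic events. Suppose that for each
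$B\in\mathcal B$, the probabilities of the members of $\mathcal B$ adjacent to
$B$, including $B$, sum to at most $1/4$. Then with positive probability no
member of $\mathcal B$ occurs.
\end{lemma}

The next two lemmas are known. We include proofs because we need the bounds.

\begin{lemma}\label{lem:fw}
For large $r$ there are $r\times r$ matrices $M$ over $\F_2$ and $M'$ over
$\F_3$, both of rank at most $\exp(O(\sqrt{\log r}\log\log r))$ and with all
diagonal entries equal to $1$, such that $M_{ij}=0$ or $M'_{ij}=0$ whenever
$i\neq j$.
\end{lemma}

\begin{proof}
Index the rows and columns by distinct elements of $\{0,1\}^h$, where
$h=\lceil\log_2r\rceil$, and let $\delta(i,j)$ be the Hamming distance. For
$p\in\{2,3\}$ let $P_p$ be the least power of $p$ that exceeds $\sqrt h$. Let the
entry in position $(i,j)$ of the matrix over $\F_p$ be $1$ if $P_p$ divides
$\delta(i,j)$, and $0$ otherwise. As $P_2P_3>h$, both entries are $1$ only if
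$i=j$.

By Lucas's theorem, the entry equals $\binom{\delta(i,j)-1}{P_p-1}$ modulo $p$.
For fixed $i$, this is an integer multilinear polynomial of degree less than
$P_p$ in the bits of $j$. So the rank is at most $(h+1)^{3\sqrt h}$.
\end{proof}

Let $H$ have $k$ vertices and $m\geq1$ edges, and put $g=\gcd(H)$. Modulo a fixed
positive degree of $H$, every multiple of $g$ is a sum of fewer than $k$ degrees.
Consequently,
\begin{equation}\label{eq:deg}
\begin{gathered}
\text{$g$ is a signed sum of at most $2k^2$ degrees of $H$, and}\\
\text{every multiple of $g$ that is at least $k^2$ is a sum of degrees of $H$.}
\end{gathered}
\end{equation}

\begin{lemma}[cf.\ Wilson~\cite{wilson2}]\label{lem:int}
Let $q\geq k+2$. Let $J$ be an integer weighting of $K_q$ whose total weight is
divisible by $m$ and whose degrees are divisible by $g$. Then $J$ is a signed sum
of at most $q^{O(1)}\sum_e|J(e)|$ copies of $H$.
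\end{lemma}

\begin{proof}
Subtract a multiple of one copy to make the total weight zero. Two copies that
differ only in the image, $u$ or $u'$, of a vertex of degree $d$ have degree
vectors that differ by $d(\mathbf 1_u-\mathbf 1_{u'})$. By~\eqref{eq:deg} we can
therefore make all degrees zero.

Next, clear each edge $uv$ that avoids $\{1,2\}$ using the alternating cycle
$uv12$. Then clear the two remaining edges at each $u\notin\{1,2,3\}$ using the
alternating cycle $u132$. What is left lies on a triangle and has all degrees
zero, so it vanishes. Finally,
\[ uv+u'v'-uv'-u'v=Q_{uv}+Q_{u'v'}-Q_{uv'}-Q_{u'v}, \]
where $Q_{uv}$ is the copy that sends a fixed edge of $H$ to $uv$ and the other
vertices to fixed places. Each step costs a factor $q^{O(1)}$.
\end{proof}

Our last tool says that a single multipartite example gives all large admissible
orders, at polynomial cost. We prove it in Section~\ref{sec:complete}.

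\begin{lemma}\label{lem:complete}
There is a constant $C$ with the following property. Let $H$ have $k$ vertices
and at least one edge, let $q\geq10k$ be prime, and suppose that $K_q[s]$
decomposes into transversal copies of $H$. Then $n_0(H)\leq(qs)^C$.
\end{lemma}

\section{Proof of Theorems~\ref{thm:dense} and~\ref{thm:all}}

The proof has three phases. In the first we replace an arbitrary graph by a dense
one. In the second we cover almost all colours of a suitable colouring by copies
of a dense graph, and in the third we cover the remaining colours. Throughout
this section $k$ is large.

\subsection{Preparations}

Let $\Gamma$ be a product of finite fields, each of order at least $q$. Name the
$q$ parts of a multipartite graph by elements of $\Gamma$ whose differences are
invertible.

A \emph{pattern} on a set $V$ assigns an element $\theta(xy)\in\Gamma$ to every
unordered pair from $V$. It has \emph{rank at most $R$} if there are maps
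$\alpha,\beta\colon V\to\Gamma^R$ such that $\theta(xy)=\alpha(x)\cdot\beta(y)$
for all ordered pairs $x\neq y$. A pattern of the form $f(x)+f(y)+c$ has rank at
most $2$. Changing the value on one pair raises the rank by at most $2$.

\begin{lemma}\label{lem:rank}
Let $s=|\Gamma|^{2R+2}$. The edges of $K_q[s]$ can be coloured with the elements
of $\Gamma$ so that the following hold.
\begin{enumerate}[(1)]
\item Every colour occurs $s^2/|\Gamma|$ times between any two parts.
\item For every pattern $\theta$ of rank at most $R$ on the set of parts, the
graph that consists of the edges of colour $\theta(ab)$ between parts $a$ and
$b$, for all $a\neq b$, is $K_q$-decomposable.
\end{enumerate}
\end{lemma}

\begin{proof}
The vertices of each part are the triples $(\xi,\zeta,f)$, where
$\xi,\zeta\in\Gamma^R$ and $f\in\Gamma[X]$ has degree at most $1$. Give the edge
between $(\xi,\zeta,f)$ in part $a$ and $(\xi',\zeta',f')$ in part $b$ the colour
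\[ \frac{\big(\xi\cdot\zeta'+f(b)\big)-\big(\xi'\cdot\zeta+f'(a)\big)}{a-b}. \]
This does not depend on the order of the two ends. Varying the constant term of
$f$ proves (1).

For (2), write $\theta(ab)=\alpha(a)\cdot\beta(b)$. Choose polynomials $z,w$ of
degree at most $1$ with coefficients in $\Gamma^R$, and a polynomial
$P(X,Y)=c_0+c_1(X+Y)+c_2XY$ over $\Gamma$. In each part $a$ take the vertex
\begin{gather*}
\xi_a=z(a)+a\alpha(a),\qquad \zeta_a=w(a)+\beta(a),\\
f_a(X)=P(a,X)-\xi_a\cdot w(X)+z(X)\cdot\beta(a).
\end{gather*}
Then
\[ \xi_a\cdot\zeta_b+f_a(b)
=a\,\theta(ab)+\big[z(a)\cdot\beta(b)+z(b)\cdot\beta(a)+P(a,b)\big]. \]
The bracket is symmetric in $a$ and $b$, so the chosen vertices span a clique
with the required colours.

Any two vertices of this clique determine $z$ and $w$, and then $P$, by
interpolation. So different choices give edge-disjoint cliques. There are
$|\Gamma|^{4R+3}=s^2/|\Gamma|$ choices, and by (1) they use every edge.
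\end{proof}

\begin{corollary}\label{cor:list}
Let $G$ be a graph and let $U\subseteq\Gamma$. Consider a list of pairs
$(\pi,\theta)$, where $\pi$ is an injection from $V(G)$ to the parts and $\theta$
is a pattern of rank at most $R$ on $V(G)$. Suppose that for any two parts $a,b$,
the colours $\theta(e)$ with $(\pi,\theta)$ in the list, $e\in E(G)$ and
$\pi(e)=ab$ run through $U$ exactly once. Then the edges of $K_q[s]$ with colours
in $U$ decompose into transversal copies of $G$.
\end{corollary}

\begin{proof}
Transfer $\theta$ to the parts by $\pi$, extending $\alpha$ and $\beta$ by zero.
In each clique given by Lemma~\ref{lem:rank}, keep the copy $\pi(G)$.
\end{proof}

We say that a family of patterns \emph{packs} $G$ if the colours $\theta(e)$ are
all distinct, as $\theta$ runs through the family and $e$ through $E(G)$. These
are the colours that the family \emph{covers}.

Suppose that $q$ is an odd prime, and identify the parts also with $\F_q$. Let
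$\mathcal A$ consist of the maps $x\mapsto\lambda x+\mu$ with $\mu\in\F_q$ and
$1\leq\lambda\leq(q-1)/2$. Given two unordered pairs in $\F_q$, exactly one
member of $\mathcal A$ sends the first to the second. So if $V(G)\subseteq\F_q$
and a family of patterns packs $G$, then the list of all $(\pi,\theta)$ with
$\pi\in\mathcal A$ and $\theta$ in the family satisfies
Corollary~\ref{cor:list}, with $U$ the set of covered colours.

Finally, on a set of $k$ vertices we fix a map $\sigma$ into $\F_2^\ell$, where
$k^2\leq2^\ell<4k^2$, such that distinct pairs $xy$ have distinct sums
$\sigma(x)+\sigma(y)$. To obtain it, identify the vertices with elements of a
field of order $2^{\ell/2}$ and let $\sigma(x)=(x,x^3)$. For $x\neq y$ the values
$x+y$ and $x^3+y^3$ determine $xy$, and hence the pair.

\subsection{Phase I: making the graph dense}

\begin{lemma}\label{lem:densify}
For every graph $H$ with $k$ vertices and at least one edge there is an
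$H$-decomposable graph $G$ with $k\leq v(G)\leq\exp(O(\log^2k))$ and
$e(G)\geq v(G)^2/72$.
\end{lemma}

\begin{proof}
Let $S=\{\sigma(x)+\sigma(y)\mid xy\in E(H)\}$, let $\delta=|S|/2^\ell$, and let
$r=\max\{1,\lfloor1/(6\delta)\rfloor\}$. Let $\Gamma$ be the field of order
$2^{\ell^2}$, viewed as the binary vectors indexed by $[\ell]\times[\ell]$. Let
$A_1,\dotsc,A_r\subseteq[\ell]\times[\ell]$ be the graphs of independent uniformly
random functions from $[\ell]$ to $[\ell]$. Write $P_i\colon\Gamma\to\F_2^\ell$
for the restriction to $A_i$.

An \emph{$i$-cube} is obtained by fixing all coordinates outside $A_i$. Call it
\emph{good} if it contains no point $w$ with $P_jw\in S$ for some $j<i$. Each
good $i$-cube gives a pattern of rank at most $2$, which sends $xy$ to the point
$w$ of the cube with $P_iw=\sigma(x)+\sigma(y)$. By the definition of good cubes,
these patterns pack $H$.

On an $i$-cube the map $P_j$ takes $2^{|A_i\cap A_j|}$ values. If the cube is
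chosen through a uniformly random point, then these values are translates of a
uniformly random element of $\F_2^\ell$. Also, $2^{|A_i\cap A_j|}$ has expectation
$(1+1/\ell)^\ell<e$ for $i\neq j$. So a random $i$-cube fails to be good with
probability at most $(r-1)e\delta<1/2$. Hence, for some choice of the sets $A_i$,
the set $U$ of covered colours has density at least $r\delta/2\geq1/24$.

Take a prime $q\in[k,2k]$ and apply Corollary~\ref{cor:list} with $R=2$. Let $G$
be the spanning subgraph of $K_q[2^{6\ell^2}]$ formed by the colours in $U$.
\end{proof}

\subsection{Phase II: covering almost all colours}

We treat bipartite graphs first. This is where the two characteristics are used.

\begin{lemma}\label{lem:bip}
Let $F$ be a bipartite graph with non-empty parts $A$ and $B$, where $|A|+|B|=k$
and $e(F)\geq|A||B|/\log\log k$. There are vector spaces $X$ over $\F_2$ and $Y$
over $\F_3$ with $|X||Y|\leq\exp((\log k)^{1+O(\eta)})$, and a family of pairs of
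injections $\varphi\colon A\to X$ and $\psi\colon B\to Y$, such that the sets
\[ \{(\varphi(x),\psi(y))\mid x\in A,\ y\in B,\ xy\in E(F)\} \]
are disjoint and cover at least $(1-2k^{-4})|X||Y|$ points of $X\times Y$.
\end{lemma}

\begin{proof}
Let $r=\lceil4\log k\log\log k\rceil$. Take the matrices $M,M'$ from
Lemma~\ref{lem:fw}; their ranks are at most some $d=(\log k)^{O(\eta)}$. Let
$\F$ and $\F'$ be fields of characteristic $2$ and $3$ with orders in
$[k^{16},3k^{16}]$, and put $X=\F^d$ and $Y=(\F')^d$. Factorise the matrices as
$M_{ji}=L_j(\alpha_i)$ and $M'_{ji}=L'_j(\beta_i)$, where $\alpha_i\in X$,
$\beta_i\in Y$, and $L_j,L'_j$ are linear functionals.

Choose independent uniformly random maps $\rho_i\colon\F\to A$ and
$\rho'_i\colon\F'\to B$ for $i\in[r]$. A point $(u,v)$ is \emph{$i$-marked} if
$\rho_i(L_iu)$ and $\rho'_i(L'_iv)$ are adjacent in $F$. A given point is unmarked
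for all $i$ with probability at most $(1-1/\log\log k)^r\leq k^{-4}$. In round
$i$ we cover most of the points whose first mark is $i$.

Partition $X\times Y$ into the rectangles
$(u_0+\F\alpha_i)\times(v_0+\F'\beta_i)$. On such a rectangle we can use the
coordinates $(t,t')=(L_iu,L'_iv)\in\F\times\F'$, since $M_{ii}=1$ and
$M'_{ii}=1$. Let $j<i$. If $M_{ji}=0$, then $L_ju$ is constant on the rectangle,
so being $j$-marked depends only on $t'$. Otherwise $M'_{ji}=0$, and being
$j$-marked depends only on $t$. Therefore the points of the rectangle with no mark
before $i$ form a product set $U\times U'$. This set does not depend on $\rho_i$
or $\rho'_i$.

For $x\in A$ let $U_x=U\cap\rho_i^{-1}(x)$, and discard elements so that all these
sets have the size $h$ of the smallest. Bounding the mean deviation of each
$|U_x|$ by its standard deviation, we see that the expected number of discarded
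elements is at most
\[ |A|\sum_{x\in A}\mathbf E\Big||U_x|-\frac{|U|}{|A|}\Big|
\leq k^{3/2}|\F|^{1/2}\leq k^{-6}|\F|. \]
In the same way, obtain sets $U'_y$ of a common size $h'$ for $y\in B$. For each
$(c,c')\in[h]\times[h']$, let $\varphi(x)$ be the $c$-th element of $U_x$ and let
$\psi(y)$ be the $c'$-th element of $U'_y$. These pairs of maps cover each point
of $\bigcup_{xy\in E(F)}U_x\times U'_y$ exactly once.

Thus every point with first mark $i$ is covered, unless one of its coordinates
was discarded, and no other point is covered in round $i$. The expected
proportion of uncovered points after all rounds is at most
$k^{-4}+2rk^{-6}\leq2k^{-4}$.
\end{proof}

For a general graph, the edges inside the two sides of a maximum cut will be
packed rather wastefully. The edges of the cut will then fill the space that they
leave.

\begin{lemma}\label{lem:almost}
Let $G$ have $k$ vertices and $m\geq k^2/(2\log\log k)$ edges, and let
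$Q\leq k^{O(1)}$. There is a product $\Gamma$ of two fields, each of order at
least $Q$, with $|\Gamma|\leq\exp((\log k)^{1+O(\eta)})$, and a family of patterns
of rank at most $8$ that packs $G$ and covers at least $(1-k^{-3})|\Gamma|$
colours.
\end{lemma}

\begin{proof}
Split $V(G)$ into sets $A$ and $B$ so that the graph $F$ of edges between them has
at least $m/2$ edges. Let $I=G-F$. Apply Lemma~\ref{lem:bip} to $F$, and write
$W=X\times Y$.

Let $S=\{\sigma(x)+\sigma(y)\mid xy\in E(I)\}$, and put $\delta=|S|/2^\ell$ and
$\tau=2^\ell/m$. Then $\tau\geq2$ and $\tau\delta\leq1/2$. Let
$j=\lceil2\tau\rceil=O(\log\log k)$ and $Z=(\F_2^\ell)^j$. We obtain pairwise
disjoint \emph{images} of $S$ in $Z$ as follows. Choose $i\in[j]$, fix the first
$i-1$ coordinates outside $S$, fix the coordinates after the $i$-th arbitrarily,
and let the $i$-th coordinate run through $S$. The number of images is
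\[ \frac{|Z|}{2^\ell}\sum_{i=0}^{j-1}(1-\delta)^i\geq\frac{|Z|}{2^\ell}\,\tau
=\frac{|Z|}m. \]
The inequality is clear for $\delta=0$. Otherwise it follows from
$1-e^{-2y}\geq y$, which holds for $0\leq y\leq1/2$, with $y=\tau\delta$. Keep
$N=\lfloor|Z|/m\rfloor$ images, and choose $Ne(F)$ elements of $Z$ outside them.

We now cover $Z\times W$. A kept image together with an element $w\in W$ gives
colours for the edges of $I$: the edge $xy$ receives $(z,w)$, where $z$ is the
point of the image that corresponds to $\sigma(x)+\sigma(y)$. There are $N|W|$
such choices. A chosen element $z\in Z$ together with a pair $(\varphi,\psi)$
gives colours for the edges of $F$: the edge $xy$ receives
$(z,\varphi(x),\psi(y))$. There are at least $(1-2k^{-4})N|W|$ such choices. All
these colours are distinct.

Match choices of the first kind with choices of the second kind. Each matched pair
defines a pattern on $V(G)$ by the same formulas. These patterns pack $G$, and
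they cover a proportion at least $(1-2k^{-4})(1-m/|Z|)\geq1-k^{-3}$ of
$Z\times W$.

If necessary, enlarge $Z\times W$ by a factor $\F_2^a\times\F_3^b$, and repeat
every pattern with every constant value in that factor. The resulting group is the
additive group of a product $\Gamma$ of two fields of order at least $Q$. On each
of $A\times A$, $A\times B$, $B\times A$ and $B\times B$, each pattern has the form
$f(x)+f'(y)$. So its rank is at most $8$.
\end{proof}

\subsection{Phase III: covering the remaining colours}

The colour of a single edge can be changed freely at a bounded cost in rank. We
use this to fill the remaining holes.

\begin{lemma}\label{lem:exact}
Let $G$ have $k$ vertices and $m\geq k^2/\log\log k$ edges. There are a prime
$q\geq10k$ and an integer $s$ with $qs\leq\exp((\log k)^{1+O(\eta)})$ such that
$K_q[s]$ decomposes into transversal copies of $G$.
\end{lemma}

\begin{proof}
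By Linnik's theorem there is a prime $q\leq k^{O(1)}$ with
$q\equiv1\pmod{20km}$. Since $\gcd(G)$ divides $2m$, Lemma~\ref{lem:int} shows
that for each $0\leq\rho<m$, the weighting $\rho K_q$ is a signed sum of
$q^{O(1)}$ copies of $G$. The images of any copy under $\mathcal A$ sum to $mK_q$
and include the copy itself. Adding these images for every negative copy, we
obtain a $G$-decomposition $\mathcal E_\rho$ of $\lambda_\rho K_q$, where
$\lambda_\rho\equiv\rho\pmod m$ and both $\lambda_\rho$ and $|\mathcal E_\rho|$ are
at most $q^{O(1)}$.

Fix an edge $e_0$ of $G$. Apply Lemma~\ref{lem:almost} to $G-e_0$, with $Q\geq q$
larger than $m|\mathcal E_\rho|+\lambda_\rho$ for every $\rho$. Let
$\rho\equiv|\Gamma|\pmod m$, write $\mathcal E=\mathcal E_\rho$ and
$\lambda=\lambda_\rho$, and put $N=(|\Gamma|-\lambda)/m\geq|\mathcal E|$. The
lemma gives at least $(1-k^{-3})|\Gamma|/(m-1)\geq N$ patterns, and we keep exactly
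$N$ of them. They leave $N+\lambda$ colours uncovered.

Form a list as follows. Include $(\pi,\theta)$ for every $\pi\in\mathcal A$ and
every kept pattern $\theta$. Also include each copy in $\mathcal E$ with a constant
pattern, using a different uncovered colour for each copy.

Fix two parts $a,b$. The entries of the first kind use each of the $N(m-1)$
covered colours once on $ab$, through edges other than $e_0$. The entries of the
second kind use $\lambda$ further colours. This leaves $N$ colours, and there are
exactly $N$ entries of the first kind with $\pi(e_0)=ab$. In these entries,
redefine $\theta(e_0)$ so that each remaining colour is used once.

Do this for all $a,b$. Each entry is changed at most once, so all patterns have
rank at most $10$. Corollary~\ref{cor:list} now applies with $U=\Gamma$ and
$s=|\Gamma|^{22}$.
\end{proof}

Theorem~\ref{thm:dense} follows from Lemmas~\ref{lem:exact}
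and~\ref{lem:complete}. For Theorem~\ref{thm:all}, apply Lemma~\ref{lem:exact} to
the graph $G$ given by Lemma~\ref{lem:densify}. Since
$\log v(G)=O(\log^2k)$, we obtain $qs\leq\exp((\log k)^{2+O(\eta)})$. Each
transversal copy of $G$ splits into transversal copies of $H$, so we can apply
Lemma~\ref{lem:complete} to $H$. This proves both theorems.

\section{Proof of Lemma~\ref{lem:complete}}\label{sec:complete}

We may delete the isolated vertices of $H$ and assume that $k\geq3$. Put $m=e(H)$
and $g=\gcd(H)$, and let $n\geq(qs)^C$ be admissible. We write $\poly$ for any
quantity that is at most $(qs)^{O(1)}$. The constant $C$ is chosen last, so that
$n$ exceeds every such quantity that we meet.

Most edges of $K_n$ will lie in a template that is already decomposable. We cover
the few other edges by copies that borrow edges from the template, and then repair
the template by local switches.

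\subsection{The template}

Fix a prime $p\in(q,2q]$ and put $x=n/(s(q-1)(q+3/4))$. Choose a power $t=p^D$
with $(q+1)^{C_0}\leq x/t<p(q+1)^{C_0}$. Let $j=\lfloor x/t\rfloor$ and
$w=s(q-1)j$. Then $w\leq\poly$ and $q+3/4\leq n/(wt)<q+1$. Hence
\[ n=w(qt+t')+h,\qquad\text{where } t/2\leq t'\leq t\text{ and }0\leq h<w. \]

\begin{claim}\label{cl:blocks}
\begin{enumerate}[(1)]
\item The graphs $K_q[w]$ and $K_{q+1}[w]$ are $H$-decomposable, and remain so
after any one transversal copy of $H$ is removed.
\item For every $y$ there is a packing of copies of $H$ into $K_{wy}$ whose
uncovered edges form a graph of maximum degree at most $\poly$.
\end{enumerate}
\end{claim}

\begin{proof}
Deleting a point from the affine plane of order $q$ gives a $K_q$-decomposition of
$K_{q+1}[q-1]$. With Theorem~\ref{thm:ces}, it follows that $K_q[(q-1)j]$ and
$K_{q+1}[(q-1)j]$ are $K_q$-decomposable. Blowing up by $s$ gives decompositions of
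$K_q[w]$ and $K_{q+1}[w]$ into transversal copies of $H$. An automorphism takes one
of these copies to any given transversal copy. This proves (1).

For (2), we may assume that $y=qy'+y''$ with $0\leq y''<q$ and
$y'\geq(q+1)^{C_0}$, since otherwise the empty packing will do. Decompose
$K_{q+1}[y']$ into copies of $K_{q+1}$, delete all but $y''$ vertices of the last
part, and blow up by $w$. By (1), this covers all edges outside $q$ cliques of order
$wy'$ and one of order $wy''$. Apply induction to these cliques.
\end{proof}

Split $V(K_n)$ into \emph{parts} $V_0,\dotsc,V_{q-1}$ of size $wt$, a part $V_q$ of
size $wt'$, and a set $V_*$ of size $h$. The \emph{template} $T$ is the complete
multipartite graph on $V_0,\dotsc,V_q$. Put $\Omega_a=\F_p^D$ for $a<q$, and let
$\Omega_q$ be a fixed subset of $\F_p^D$ of size $t'$.

An \emph{arrangement} consists of a bijection $V_a\to\Omega_a\times[w]$ for each
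$a$. The first coordinate of the image of a vertex $z$ is its \emph{label}
$\bar z$. The vertices of one part with a given label form a \emph{cell}.

A \emph{line} is an affine map $\ell\colon\F_p\to\F_p^D$. Its \emph{block} is the
subgraph of $T$ induced by the cells with label $\ell(a)$ in $V_a$, for
$0\leq a\leq q$. The last of these cells is absent if $\ell(q)\notin\Omega_q$. The
blocks partition $T$, and each is a copy of $K_q[w]$ or $K_{q+1}[w]$. In
particular, $T$ is $H$-decomposable.

Fix parts $a\neq b$ with $b\neq q$. Let $\ell(x,y)$ be the line with value $x$ at
$a$ and value $y$ at $b$. For $\kappa\in\F_p^D$ define the \emph{sheet}
\[ S(x,y;\kappa)=\big(\ell(x+\lambda\kappa,\,y+\mu\kappa)\big)_{\lambda,\mu\in\F_p}. \]
If $\kappa\neq0$, then the blocks of a sheet together form a complete multipartite
graph.

For $u,u'\in V_a$ and $v',v''\in V_b$, the signed graph
\[ uv''+u'v'-uv'-u'v'' \]
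is a \emph{switch}, and we say that it \emph{takes} the edges $uv'$ and $u'v''$.
Given a \emph{helper} $y\in\Omega_b$, the \emph{support} of the switch is the list
of lines in the three sheets
\[ S_1=S(\bar u,y;\bar u'-\bar u),\qquad S_2=S(\bar u,y;\bar v'-y),\qquad
S_3=S(\bar u',y;\bar v''-y). \]
Here the line $\ell(\bar u,y)$, which is in $S_1$ and $S_2$, is listed once. So is
the line $\ell(\bar u',y)$, which is in $S_1$ and $S_3$.

\begin{claim}\label{cl:switch}
If the $3p^2-2$ lines in the support are distinct, then the sum of their blocks and
the switch is $H$-decomposable.
\end{claim}

\begin{proof}
Decompose each block, and fix $v\in V_b$ with label $y$. Interchange $v$ and $v'$ in
all copies that come from $S_2$. Interchange $v$ and $v''$ in all copies that come
from $S_3$. These maps are automorphisms of the graphs of the two sheets, so the sum
of all copies does not change.

Now consider the copies that came from $S_1$. Before the interchanges, they joined
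$u$ and $u'$ to the same set $N$, which contains $v$. The edge $uv$ lay in the block
of $\ell(\bar u,y)$, and $u'v$ lay in the block of $\ell(\bar u',y)$. So they now
join $u$ to $N-v+v'$ and $u'$ to $N-v+v''$. Interchange $u$ and $u'$ in these
copies. This changes the sum by exactly the switch.
\end{proof}

\subsection{Covering the edges outside the template}

We specify all corrections before we choose the arrangement. For this purpose we
allow ourselves to add \emph{virtual} vertices to the parts. At the end, each virtual
vertex will be placed on a real vertex with the same part and label. For now, the
label of each real vertex is a variable. A \emph{new} vertex is a virtual vertex, not
used before, whose label is a variable of its own. A variable that belongs to part
$a$ takes values in $\Omega_a$.

Apply Claim~\ref{cl:blocks}(2) inside each part. We cover the other edges outside $T$
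in three steps.

First, extend each uncovered edge inside a part to a copy of $H$, using $k-2$ new
vertices in distinct other parts.

Second, extend each edge inside $V_*$ to a copy of $H$, using $k-2$ real vertices in
distinct parts. We use disjoint sets of real vertices for different edges.

Third, consider the vertices $z\in V_*$ in turn. The number of edges at $z$ that are
still uncovered is at least $n/2$ and is divisible by $g$. By~\eqref{eq:deg} we can
partition their other ends into classes whose sizes are degrees of $H$. Say that two
vertices \emph{conflict} if they lie in the same part or are joined in a copy chosen
in the second step or for an earlier $z$. Each vertex has at most
$n/q+\poly\leq2n/q$ conflicts.

Choose the partition, with the given sizes, to have as few conflicts inside classes
as possible. Suppose that a vertex $x$ has a conflict in its class $A$. At most
$4kn/q+k<n/2$ vertices lie in $A$, conflict with a member of $A$, or share a class
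with a vertex that conflicts with $x$. Exchanging $x$ with any other of the
partitioned vertices would reduce the number of conflicts. So no class contains a
conflict. For each class, take a copy of $H$ in which the neighbourhood of $z$ is
that class and all remaining vertices are new and lie in distinct other parts.

Let $L$ consist of the edges of these \emph{covering copies} that join two different
parts. It is a simple graph on real and virtual vertices, with maximum degree at most
$\poly$ and at most $n\cdot\poly$ edges. Since $n$ is admissible and $T$ is
$H$-decomposable, $m$ divides $e(L)$ and $g$ divides every degree of $L$. It remains
to place the virtual vertices so that $T-L$ is $H$-decomposable.

\subsection{Reducing to switches}

In a signed graph, the \emph{profile} of a vertex in part $a$ is the vector that
records, for each $b\neq a$, the total weight of its edges to part $b$. We shall add
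and subtract transversal copies of $H$ to make all profiles of $L$ zero.

\emph{Step 1.} Contract each part of $L$ to a point, and apply Lemma~\ref{lem:int}.
Realise each resulting copy on $k$ new vertices, and add it to $L$ with the opposite
sign. We have used at most $n\cdot\poly$ copies, and now the profiles in each part
sum to zero.

\emph{Step 2.} The profiles in part $a$ lie in the lattice of integer vectors whose
coordinate sum is divisible by $g$. For a fixed $b_0\neq a$, this lattice has the
basis consisting of $g\mathbf 1_{b_0}$ and the vectors
$\mathbf 1_b-\mathbf 1_{b_0}$. Call a $0/1$ vector a \emph{star} if its coordinate
sum is a degree of $H$. Each $\mathbf 1_b-\mathbf 1_{b_0}$ is a difference of two
stars. By~\eqref{eq:deg}, every basis vector is then a signed sum of at most $\poly$
stars.

Expand the profiles in this basis. The coefficients are at most $\poly$ in absolute
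value, and those of each basis vector sum to zero over the part. So we can cancel all
profiles by moving stars between vertices of the same part, with at most $\poly$ moves
at each vertex. To move a star from $z$ to $z'$, add $Q'-Q$. Here $Q$ and $Q'$ are
transversal copies that send a vertex of $H$ of the right degree to $z$ and to $z'$
respectively, and send all other vertices to the same new vertices in suitable parts.
This changes no other profile.

\emph{Step 3.} We replace the negative copies by copies that lie inside blocks. Index
$V(H)$ by $\mathbb Z_k$, and let $Q$ be a negative copy that sends $i$ to a vertex
$z_i$ in part $a_i$. For each $i$, introduce a fresh variable, called a \emph{pivot}.
It belongs to part $q$ if $a_i\neq q$, and to part $0$ otherwise. Let $\ell_i$ be the
line that takes the value $\bar z_i$ at $a_i$ and the value of the pivot at the part
of the pivot.

For $i'\neq i$, introduce a \emph{derived} virtual vertex $z_{i,i'}$ in part $a_{i'}$
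with label $\ell_i(a_{i'})$. By the choice of the pivot's part, this label always lies
in $\Omega_{a_{i'}}$. Put $z_{i,i}=z_i$. Let $Q_i$ be the copy
$i'\mapsto z_{i,i'}$, which we call \emph{local}, and let $P_c$ be the copy
$i'\mapsto z_{i'+c,i'}$. Replace $-Q$ by
\[ \sum_{c\neq0}P_c-\sum_iQ_i. \]
Each derived vertex plays the same role in one positive and one negative copy, so no
profile changes.

We have arrived at a signed graph
\begin{equation}\label{eq:M}
M=L+\sum_{P\in\mathcal P}P-\sum_{Q\in\mathcal N}Q
\end{equation}
with all profiles zero, where $\mathcal P$ is a family of transversal copies and
$\mathcal N$ is the family of local copies. By construction, no edge occurs twice on
the right-hand side.

\emph{Step 4.} Between any two parts, $M$ splits into closed walks
$z_1\dotsm z_{2l}$ with alternating signs and $l\geq2$. For each such walk, take new
vertices $z'_1,\dotsc,z'_{2l}$, where $z'_i$ lies in the one of the two parts that
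does not contain $z_i$. Call them \emph{ladder vertices}. The $4$-cycles
\[ z_iz_{i+1}z'_{i+1}z'_i\quad(i\in\mathbb Z_{2l})\qquad\text{and}\qquad
z'_iz'_{i+1}z'_{2l-i}z'_{2l+1-i}\quad(1\leq i<l) \]
tile a disc bounded by the walk. Orient them coherently, and give each edge of each
cycle a sign according to the part that it leaves. Then every cycle is a switch, and
the interior edges cancel.

Choosing the orientations suitably, we have written $-M$ as a sum of switches. The
edges that they take are the positive edges of $M$ and the interior edges, and each is
taken once. For each switch, name its two parts $a$ and $b$ so that $b\neq q$, and
give it a fresh variable in part $b$ as its helper.

\subsection{Choosing the arrangement}

Let $\mathcal L$ be the list that consists of the line $\ell_i$ of every local copy and
the support of every switch. The values of these lines are $\F_p$-linear forms in the
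variables. Each line involves at most $9$ variables, each variable is involved in at
most $\poly$ lines, and $|\mathcal L|\leq n\cdot\poly$.

\begin{claim}\label{cl:formal}
Regard the lines in $\mathcal L$ as formal expressions in the variables.
\begin{enumerate}[(1)]
\item The values of any one line at two distinct points are linearly independent.
\item The lines are pairwise distinct.
\item The difference of two of the lines involves at least two variables.
\end{enumerate}
\end{claim}

\begin{proof}
The label of a derived vertex is a combination of one other variable and its pivot, in
which the pivot has a non-zero coefficient. It follows that any two distinct vertices
have linearly independent labels. This proves (1) for the lines of local copies. For a
switch, (1) follows from the definition of the sheets, because the helper $y$ occurs in
no label.

For (2), consider a single switch first. The direction of each sheet is a non-zero
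form, so the lines within a sheet are distinct. The directions of $S_2$ and $S_3$
involve $y$ and that of $S_1$ does not, so $S_1$ shares only the stated line with each
of them. If $S_2$ and $S_3$ shared a line, then comparing coefficients of $y$ would give
$\bar u-\bar u'=\lambda(\bar v''-\bar v')$ for some $\lambda$. This is impossible, since
one of $u,u'$ is a ladder vertex, whose variable occurs in no other label.

Every line in the support involves $y$, except for $\ell(\bar u,\bar v')$ and
$\ell(\bar u',\bar v'')$. So it remains to compare the lines through taken edges and the
lines of local copies. A taken edge is of one of three types:
\begin{itemize}
\item neither end is derived;
\item one end is a ladder vertex;
\item the ends are derived vertices with different pivots.
\end{itemize}
At any third part, the line through the edge has a value that combines the labels of the
two ends with non-zero coefficients. In the three cases, this value involves two
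variables that are not pivots, a ladder variable and another variable, or two pivots. So
it is not the label of a vertex. Thus the line passes through exactly two vertices, and
determines the edge. The line of a local copy passes through $k\geq3$ vertices and has
its own pivot. This proves (2).

For (3), take any line $\ell_0$, and for every $a$ give all variables of part $a$ the
value $\ell_0(a)$. Then every line in $\mathcal L$ becomes $\ell_0$. A non-zero
difference that involved a single variable could not vanish for all $\ell_0$.
\end{proof}

Now choose the arrangement uniformly at random. Give every other variable an independent
uniform value, which we regard as the image of a fixed element under its own random
permutation. Conditional on the positions of at most $18$ other variables, a variable
takes any given value with probability at most $3/t$.

Say that two lines of $\mathcal L$ \emph{collide} if they evaluate to the same line. This
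is a linear system in at most $18$ variables. By Claim~\ref{cl:formal}, the system has
rank at least $1$, and it has rank $2$ if the two lines share no variable. Both statements
remain true after any one variable is fixed. So the probability of a collision is $O(1/t)$
in general and $O(1/t^2)$ for lines with no common variable, even conditional on the
position of one variable.

Split each collision into atomic events by specifying the positions of all its variables.
The events that involve a given variable have total probability at most
\[ \poly\cdot\Big(\frac{\poly}t+\frac{n\cdot\poly}{t^2}\Big)\leq\frac{\poly}t. \]
The same bound holds for the events that use a given position in $\Omega_a\times[w]$. To
see this, note that each of the $|V_a|$ real vertices of part $a$ occupies that position
with probability $1/|V_a|$, and apply the conditional bounds. Each event has at most $18$
conditions, and $t\geq n/\poly$. So Lemma~\ref{lem:lll} applies if $C$ is large enough,
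and there is an outcome in which all lines of $\mathcal L$ are distinct.

Fix this outcome, and place each virtual vertex on a real vertex in the cell with its
label. The vertices of each of our copies remain distinct, since a virtual vertex is the
only vertex of that copy in its part. By~\eqref{eq:M},
\[ T-L=\sum_{P\in\mathcal P}P+\Big(T-\sum_{Q\in\mathcal N}Q-M\Big). \]
The bracket is a sum of three kinds of terms: untouched blocks, blocks with one local
copy removed, and the blocks of a support together with their switch. All of these are
$H$-decomposable by Claims~\ref{cl:blocks} and~\ref{cl:switch}. Hence $T-L$ is a sum of
copies of $H$. Adding the covering copies and the packings inside the parts, we express
$K_n$ as a sum of copies of $H$. This proves Lemma~\ref{lem:complete}.\qed

\begin{thebibliography}{99}

\bibitem{alon} N. Alon, The Shannon capacity of a union, \emph{Combinatorica} 18 (1998),
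301--310.

\bibitem{bbr} D.~A.~M. Barrington, R. Beigel and S. Rudich, Representing Boolean functions
as polynomials modulo composite numbers, \emph{Comput. Complexity} 4 (1994), 367--382.

\bibitem{blom} R. Blom, An optimal class of symmetric key generation systems, in
\emph{Advances in Cryptology: EUROCRYPT 84}, Springer, 1985, 335--338.

\bibitem{ces} S. Chowla, P. Erd\H{o}s and E.~G. Straus, On the maximal number of pairwise
orthogonal Latin squares of a given order, \emph{Canad. J. Math.} 12 (1960), 204--208.

\bibitem{flm} A. Ferber, C. Lee and F. Mousset, Packing spanning graphs from separable
families, \emph{Israel J. Math.} 219 (2017), 959--982.

\bibitem{fw} P. Frankl and R.~M. Wilson, Intersection theorems with geometric consequences,
\emph{Combinatorica} 1 (1981), 357--368.

\bibitem{gklo} S. Glock, D. K\"uhn, A. Lo and D. Osthus, The existence of designs via
iterative absorption: hypergraph $F$-designs for arbitrary $F$, \emph{Mem. Amer. Math.
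Soc.} 284 (2023).

\bibitem{glt} V. Gruslys, I. Leader and T.~S. Tan, Tiling with arbitrary tiles,
\emph{Proc. London Math. Soc.} 112 (2016), 1019--1039.

\bibitem{hs} D.~G. Harris and A. Srinivasan, A constructive algorithm for the LLL on
permutations, arXiv:1612.02663.

\bibitem{keevash1} P. Keevash, The existence of designs, arXiv:1401.3665.

\bibitem{keevash2} P. Keevash, A short proof of the existence of designs, arXiv:2411.18291.

\bibitem{kkot} J. Kim, D. K\"uhn, D. Osthus and M. Tyomkyn, A blow-up lemma for approximate
decompositions, \emph{Trans. Amer. Math. Soc.} 371 (2019), 4655--4742.

\bibitem{linnik} Yu.~V. Linnik, On the least prime in an arithmetic progression I,
\emph{Mat. Sbornik} 15 (1944), 139--178.

\bibitem{ls} L. Lu and L. Sz\'ekely, Using Lov\'asz Local Lemma in the space of random
injections, \emph{Electron. J. Combin.} 14 (2007), R63.

\bibitem{nw} N. Nisan and A. Wigderson, Hardness vs randomness, \emph{J. Comput. System
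Sci.} 49 (1994), 149--167.

\bibitem{rrv} R. Raz, O. Reingold and S. Vadhan, Extracting all the randomness and reducing
the error in Trevisan's extractors, \emph{J. Comput. System Sci.} 65 (2002), 97--128.

\bibitem{wilson3} R.~M. Wilson, Constructions and uses of pairwise balanced designs,
\emph{Math. Centre Tracts} 55 (1974), 18--41.

\bibitem{wilson1} R.~M. Wilson, An existence theory for pairwise balanced designs III,
\emph{J. Combin. Theory Ser. A} 18 (1975), 71--79.

\bibitem{wilson2} R.~M. Wilson, Decompositions of complete graphs into subgraphs isomorphic
to a given graph, \emph{Congr. Numer.} 15 (1976), 647--659.

\end{thebibliography}

\end{document}
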